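\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{num}[theorem]{}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[$E_8$-covers and Weil classes]
{$E_8$-covers and Weil classes on abelian varieties\\ with Gaussian multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

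\section*{Introduction}

The standard test of the Hodge conjecture for abelian varieties goes back to
Weil \cite{W}. Suppose that an imaginary quadratic field $K\subset\bC$ acts,
up to isogeny, on a complex abelian variety $A$ of dimension $n$. Then
$H^1(A,\bC)=H^+\oplus H^-$, where $K$ acts on $H^+$ through the inclusion and
on $H^-$ through its conjugate. The \emph{signature} $(p,q)$ records the
dimensions of the spaces of holomorphic forms in $H^+$ and $H^-$. If $p=q$, the
plane $\bigwedge^n_KH^1(A,\bQ)\subset H^n(A,\bQ)$ consists of Hodge classes,
the \emph{Weil classes}. For $n\geq4$ they are in general not polynomials in
divisor classes. A compatible polarization defines a Hermitian form on
$H^1(A,\bQ)$, and $A$ is called \emph{split} if this form is hyperbolic.

Schoen \cite{S1,S2} found cycles representing Weil classes on Prym varieties of
cyclic covers. His method treats the split sixfolds for $\bQ(\sqrt{-3})$ and,
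by work of Koike \cite{Ko}, for $\bQ(i)$. Markman \cite{M} proved that Weil
classes are algebraic on all fourfolds and on all split sixfolds, for every
$K$. A manuscript claiming the case of split eightfolds \cite{O2} has been
withdrawn. The Hodge conjecture for abelian varieties of CM type is the subject
of \cite{O1}. We use none of these results.

From now on $K=\bQ(i)$, and we speak of \emph{Gaussian multiplication}. Let $E$
be the elliptic curve with Gaussian multiplication of signature $(1,0)$. Our
main result is the following.

\begin{theorem}\label{main}
Let $A$ be any abelian sevenfold with Gaussian multiplication of signature
$(3,4)$. Then the Weil classes on the eightfold $A\times E$ are algebraic. More
generally, if $A$ has signature $(p,q)$ with $p\leq 3$ and $p\leq q\leq4$, then
the Weil classes on $A\times E^{q-p}$ are algebraic.
\end{theorem}

There is no condition on the discriminant, so sixfolds which are not split are
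included. The sevenfolds in the theorem have $12$ moduli, of which cyclic
covers of degree four account for at most $9$. We reach all of them with a much
larger group. Let $\Lambda$ be the $E_8$ lattice, and let
$\Gamma\subset\mathrm{GL}(\Lambda\otimes K)$ be the finite group generated by
$W(E_8)$ and the scalar $i$. A $\Gamma$-cover $X\to\bP^1$ has a Prym variety
$P(X)$ with Gaussian multiplication, attached to the representation
$\Lambda\otimes K$.

\begin{theorem}\label{unif}
There is a $12$-dimensional Hurwitz space of $\Gamma$-covers of $\bP^1$ with
$15$ branch points whose Prym map dominates a moduli space of polarized abelian
sevenfolds with Gaussian multiplication of signature $(3,4)$. Every abelian
sevenfold of this signature is $K$-linearly isogenous to a member of that
moduli space.
\end{theorem}

Split eightfolds have $16$ moduli, and Schoen's construction covers at most
$12$ of them. Here we fall one parameter short of the whole family.

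\begin{theorem}\label{divisor}
There is a moduli space of split abelian eightfolds with Gaussian
multiplication containing an irreducible divisor $Z$ at all of whose points the
Weil classes are algebraic. The very general point of $Z$ has Hodge group
$\SU(4,4)$.
\end{theorem}

\begin{corollary}\label{hodge}
Let $A$ be a very general sevenfold with Gaussian multiplication of signature
$(3,4)$, or a very general member of $Z$. Then the Hodge conjecture holds for
$A^m\times E^n$ for all $m,n\geq0$. In the first case $A$ also satisfies
Grothendieck's generalized Hodge conjecture.
\end{corollary}

The proof has two parts. First we show that the determinant of an isotypic
piece of the cohomology of a Galois cover, viewed as a motive, does not change
when the cover moves. For characters this rests on the geometry of the Abel map
used by Deligne \cite{D2} and Schoen \cite{S1}; see also Patel and Zhang
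\cite{PZ} for unramified abelian covers. The passage to arbitrary
representations is by Brauer induction, as in the theory of local constants
\cite{D1}. Then we compute the rank of the Prym map on a degenerate cover. Prym
varieties of Weyl group covers were studied by Kanev \cite{Ka}. Two techniques
in our computation, namely letting equal reflections collide in pairs and
testing the rank on quadratic forms attached to nested sets of branch points,
are taken from Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO}, who used
them for $W(E_6)$-covers.

Section \ref{sec:det} deals with determinants. Section \ref{sec:e8} introduces
the lattice and the Prym map, and Section \ref{sec:deg} the two pieces of the
degenerate cover. Theorems \ref{main} and \ref{unif} are proved in Section
\ref{sec:seven}, Theorem \ref{divisor} in Section \ref{sec:eight}, and
Corollary \ref{hodge} in Section \ref{sec:hodge}.

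\section{Determinants of Prym varieties}\label{sec:det}

\begin{num}
We work with motives of smooth projective complex varieties modulo homological
equivalence, with complex coefficients. Morphisms are thus complex linear
combinations of classes of algebraic correspondences, and the Betti realization
is faithful. A \emph{line} is a motive with one-dimensional realization. By
faithfulness, two lines are isomorphic as soon as there are non-zero morphisms
in both directions. In particular, evaluation and coevaluation show that every
line is invertible. If $H\subset H^1(Y,\bC)$ is the image of an algebraic
projector and has dimension $n$, then $\det H\subset H^n(Y^n,\bC)$ is a line.
Determinants turn direct sums into tensor products.
\end{num}

\begin{num}\label{weil}
If $A$ has Gaussian multiplication and dimension $n$, put $\Delta(A)=\det H^+$.
Pull-back by the diagonal and by the addition map identifies it with
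$\bigwedge^nH^+\subset H^n(A,\bC)$. Write $\ov A$ for $A$ with the conjugate
action. Then
\[
\Delta(A\times B)\cong\Delta(A)\otimes\Delta(B),\qquad
\Delta(A)\otimes\Delta(\ov A)\cong\bC(-n).
\]
In signature $(p,p)$, the complexified Weil plane is the sum of
$\bigwedge^nH^+$ and its conjugate, and these two lines pair non-trivially.
Hence the Weil classes are algebraic if and only if $\Delta(A)\cong\bC(-p)$.
\end{num}

\begin{num}
Let $G$ be a finite group and $X\to C$ a branched $G$-cover of smooth
projective curves. Throughout, $X$ may be disconnected. For a complex
representation $\rho$ put $H(X,\rho)=(H^1(X,\bC)\otimes\rho)^G$.

Suppose that $C$ is connected, of genus $\gamma$, and that $\chi$ is a
one-dimensional representation. It defines a local system $L$ of rank one on
$U=C\setminus S$, where $S$ is the set of points at which the local monodromy
is non-trivial. We have $H(X,\chi)=H^1_c(U,L)$.
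\end{num}

\begin{lemma}\label{rankone}
If $L$ is non-trivial, the isomorphism class of the line $\det H(X,\chi)$
depends only on $\gamma$ and on the local monodromies of $L$.
\end{lemma}

\begin{proof}
Put $b=|S|$. The compactly supported cohomology of $L$ lies in degree one and
has dimension $n=2\gamma-2+b$, which we may assume positive. The local system
$L^{\boxtimes n}$ descends to a local system $L^{(n)}$ on the symmetric product
$U^{(n)}$, and $H^n_c(U^{(n)},L^{(n)})=\det H(X,\chi)$. Let $P$ be the fibre of
the Abel map $U^{(n)}\to\Pic^n(C)$ over $\omega_C(S)$.

Suppose first that $b>0$, so that $b\geq2$. For a line bundle
$M\neq\omega_C(S)$ of degree $n$ we have $H^1(M(-S))=0$, so the evaluation of
$H^0(M)$ on $S$ is surjective. The fibre over $M$ is therefore a bundle of
affine spaces over $\bG_m^b/\bG_m$. On this fibre $L^{(n)}$ is pulled back from
the local system $\cK$ on the torus whose monodromies around the coordinate
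hyperplanes are the local monodromies of $L$. As $\cK$ is non-trivial, these
fibres have no compactly supported cohomology. Taking residues makes $P$ a
bundle of affine $\gamma$-spaces over
\[
Q=\{r\in\bG_m^b: r_1+\dots+r_b=0\}/\bG_m,
\]
and $L^{(n)}|_P$ is again the pull-back of $\cK$. Restriction followed by
integration along the fibres thus gives isomorphisms
\begin{equation}\label{restr}
\det H(X,\chi)\cong H^n_c(P,L^{(n)})\cong H^{b-2}_c(Q,\cK).
\end{equation}
The variety $Q$ is either a point, or the complement in $\bP^{b-2}$ of a normal
crossing divisor along each component of which $\cK$ has non-trivial monodromy.
So $H^*_c(Q,\cK)=H^*(Q,\cK)$, and the cup product pairs $H_c^{b-2}(Q,\cK)$
perfectly with $H_c^{b-2}(Q,\cK^{-1})$.

Take two sets of data with the same genus and local monodromies, distinguished
by the indices $1,2$. Then $Y=P_1\times_QP_2$ is a closed $n$-dimensional
subvariety of $U_1^{(n)}\times U_2^{(n)}$ on which
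$L_1^{(n)}\boxtimes(L_2^{-1})^{(n)}$ is trivial. By \eqref{restr}, integration
over $Y$ is non-zero on
\begin{equation}\label{pair}
\det H(X_1,\chi_1)\otimes\det H(X_2,\chi_2^{-1}).
\end{equation}

If $b=0$, then $P=\bP^{\gamma-1}$, and its complement is a projective bundle
over $\Pic^n(C)\setminus\{\omega_C\}$. The system $L^{(n)}$ comes from a
non-trivial, hence acyclic, local system of rank one on $\Pic^n(C)$. So the
complement of $P$ has compactly supported cohomology only in odd degrees, and
restriction to $P$ is injective in degree $n=2\gamma-2$. In this case
integration over $Y=P_1\times P_2$ is non-zero on \eqref{pair}.

In both cases, pull $Y$ back to $X_1^n\times X_2^n$. The local system becomes
canonically trivial there, so its trivialization along $Y$ attaches a complex
weight to each component. Taking closures, we get an algebraic cycle with
complex coefficients which pairs non-trivially with \eqref{pair}. By Poincar\'e
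duality on $X_2$, this is a non-zero morphism
$\det H(X_1,\chi_1)\to\det H(X_2,\chi_2)$. Exchanging the indices finishes the
proof.
\end{proof}

\begin{proposition}\label{constant}
Let $\rho$ be any complex representation of $G$.
\begin{enumerate}
\item The isomorphism class of $\det H(X,\rho)$ is constant in connected
families of smooth $G$-covers.
\item If all inertia groups of $X\to C$ have order at most two, then
$\det H(X,\rho)$ is a Tate motive.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $\rho\mapsto\det H(X,\rho)$ extends to a homomorphism from the additive
group of virtual representations to the group of lines. By Brauer's theorem,
the former is generated by representations induced from one-dimensional
representations of subgroups. By Frobenius reciprocity we may replace $G$ by
such a subgroup and $\rho$ by a one-dimensional $\chi$. We may then treat the
components of $X/G$ separately. If $L$ is trivial, the determinant is
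$\bC(-\gamma)$. Otherwise (1) follows from Lemma \ref{rankone}.

In case (2) all local monodromies of $L$ along $S$ equal $-1$, so $|S|$ is
even. Lemma \ref{rankone} lets us replace $X$ by a connected double cover of
$C$ branched along $S$. The determinant is then the top cohomology of its Prym
variety, which is a Tate motive.
\end{proof}

\section{The $E_8$ lattice and the Prym map}\label{sec:e8}

\begin{num}\label{lattice}
The roots of $\Lambda\subset\bR^8$ are the vectors $\pm e_j\pm e_k$ with
$j\neq k$, and the vectors $\frac12(\pm1,\dots,\pm1)$ with an even number of
minus signs. We extend the scalar product $(\ ,\ )$ bilinearly to
$\Lambda_\bC$. Define $J\in W(E_8)$ by $Je_{2k-1}=e_{2k}$ and
$Je_{2k}=-e_{2k-1}$. Let $U$ be its $i$-eigenspace, so that
$\Lambda_\bC=U\oplus\ov U$. The involution
\[
\eps=-iJ\in\Gamma
\]
acts by $1$ on $U$ and by $-1$ on $\ov U$. We split $U=U_1\oplus U_2$ according
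to the first four and the last four coordinates.

A real vector $x$ will be written $[z_1,z_2,z_3,z_4]$, where
$z_k=x_{2k-1}+ix_{2k}$. Its projection to $U$ is
$u(x)=\frac12\sum z_k(e_{2k-1}-ie_{2k})$. So the complex linear relations among
vectors $u(x)$ are those among the corresponding rows $[z_1,\dots,z_4]$.
\end{num}

\begin{num}\label{N}
Put $\kappa=(1+i)/2$, and consider the vectors
\[
y_1=(1,0),\quad y_2=(0,1),\quad y_3=(\kappa,\kappa),\quad
y_4=(\kappa,\ov\kappa)
\]
in $\bC^2$. Let $N=\{a\in\bC^4:\sum a_jy_j=0\}$. In terms of the coordinates
$(a_3,a_4)$ on $N$, the four linear forms $a_j$ are the rows
\[
n_1=-\kappa(1,1),\quad n_2=-\kappa(1,-i),\quad n_3=(1,0),\quad n_4=(0,1).
\]
Thus $N\otimes\ov N$ consists of the $4\times4$ matrices $(n_jMn_k^*)$, where
$M$ is a $2\times2$ matrix.
\end{num}

\begin{lemma}\label{lemN}
A matrix in $N\otimes\ov N$ with zero diagonal is zero. Moreover
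$N\cap\ov N=0$.
\end{lemma}

\begin{proof}
The Hermitian forms $|a_3+a_4|^2$, $|a_3-ia_4|^2$, $|a_3|^2$, $|a_4|^2$ are
linearly independent, which gives the first claim. The second holds because
$y_1,\dots,y_4$ are linearly independent over $\bR$.
\end{proof}

\begin{num}
Let $\rho^+$ be the tautological representation of $\Gamma$ on $\Lambda_\bC$,
and $\rho^-$ its complex conjugate. The form $(\ ,\ )$ is an invariant pairing
between them, and $\rho^\pm(\eps)=\pm\eps$. For a $\Gamma$-cover $X\to\bP^1$ we
define $P(X)$, up to isogeny, by
\[
H^1(P(X),\bQ)=\bigl(H^1(X,\bQ)\otimes_\bQ(\Lambda\otimes K)\bigr)^\Gamma .
\]
It has Gaussian multiplication, with $H^\pm=H(X,\rho^\pm)$. The intersection
form of $X$ and the form on $\Lambda$ give it a compatible polarization.
Morphisms of Hodge structures of weight one are algebraic, so
$\Delta(P(X))\cong\det H(X,\rho^+)$.

Let $V^\pm(X)$ be the space of sections of $\omega_X\otimes\Lambda_\bC$ which
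are equivariant for $\rho^\pm$. We use this notation for nodal $X$ as well. The
signature of $P(X)$ is $(\dim V^+,\dim V^-)$.
\end{num}

\begin{num}\label{codiff}
Fix the $K$-vector space $H^1(P(X),\bQ)$ and its polarization. The polarized
$K$-linear Hodge structures on it form the Hermitian symmetric domain $\cD$ of
$\SU(p,q)$, whose arithmetic quotients are the moduli spaces of the
introduction. The cotangent space of $\cD$ at $P(X)$ is $V^+\otimes V^-$.
Moving the branch points of $X$ gives a Hurwitz space with cotangent space
$H^0(\omega_X^{\otimes2})^\Gamma$. The derivative of a period map is the cup
product with the Kodaira--Spencer class. By Serre duality, the codifferential
of the Prym map is therefore, up to a non-zero scalar,
\[
\mu\colon V^+(X)\otimes V^-(X)\longrightarrow H^0(\omega_X^{\otimes2})^\Gamma,
\qquad\alpha\otimes\beta\longmapsto(\alpha,\beta).
\]
\end{num}

\section{Degenerations of $\Gamma$-covers}\label{sec:deg}

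\begin{num}\label{nodal}\textbf{The nodal cover.}
Choose roots $r_1,\dots,r_k$ and numbers $w_1,\dots,w_k\in\bC^*$ with distinct
squares. Start from the double cover $w\mapsto z=w^2$, with group
$\langle\eps\rangle$, and induce it to a $\Gamma$-cover of the $z$-line. Glue
the point $w_j$ to its image under the reflection $s_j$ in $r_j$, and do the
same for all $\Gamma$-translates of this pair. Call the resulting nodal curve
$X'$. Its nodes over $w_j^2$ are smoothed by replacing $w_j^2$ with two branch
points $w_j^2\pm\tau$, both with monodromy $s_j$.

An equivariant form on $X'$ is determined by its restriction to the $w$-line.
The residue condition at the node $w_j$ says that $s_j$ negates the residue,
which therefore lies in $\bC r_j$. Put
\[
\varphi_j^\pm=\Bigl(\frac{r_j}{w-w_j}\pm\frac{\eps r_j}{w+w_j}\Bigr)dw,
\qquad u_j=u(r_j).
\]
The equivariant sections of the dualizing sheaf which are allowed simple poles
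over $z=\infty$ are then, for $\rho^+$ and $\rho^-$ respectively,
\[
\alpha_a=\sum a_j\varphi_j^+,\qquad\beta_b=\sum b_j\varphi_j^-
\qquad(a,b\in\bC^k).
\]
Their residues at $w=\infty$ are $-2\sum a_ju_j$ and $-2\sum b_j\ov u_j$.
\end{num}

\begin{num}\label{core}\textbf{The auxiliary cover.}
For a small real number $c>0$, consider the map of degree four
\[
t=f(y)=\frac{y^2(y-c)^2}{y^2-1}.
\]
Its critical points outside $f^{-1}\{0,\infty\}$ are the three roots of
$y^3-2y+c$. The critical values are $4\pm4\sqrt2\,c+O(c^2)$ and
$-c^4/16+O(c^5)$, so they are distinct. Let $y^{(1)},\dots,y^{(4)}$ be the
local branches of $f^{-1}$. Using one and the same branch of $t^{1/4}$, put
\[
m_j=t^{1/4}\bigl(y^{(j)}(y^{(j)}-c)\bigr)^{-1/2}.
\]
This is a branch of $(y^2-1)^{-1/4}$ evaluated at $y^{(j)}$.

Continuation along a loop with winding number $\nu$ about $t=0$ transforms the
vector $(m_1,\dots,m_4)$ by $i^\nu\sigma$, where $\sigma$ is a signed
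permutation matrix. Around each of the three critical values above, $\sigma$ is
the reflection in a root $e_j\pm e_k$. Around $0$ it is a product of two
disjoint signed transpositions, and $\sigma^2=-1$. We choose the numbering and
the signs of the square roots so that this last matrix is $-J$ on $\bR^4$, with
$y^{(1)},y^{(2)}$ near $0$ and $y^{(3)},y^{(4)}$ near $c$. These loops generate
the fundamental group, so $\sigma$ always lies in $W(D_4)$. Hence
\[
i^\nu\bigl(\sigma\oplus(-J)^\nu\bigr)\in\Gamma
\]
is the monodromy of a smooth $\Gamma$-cover $X''$ of the $t$-line. It has five
branch points, and its monodromy at $t=0$ is $\eps$.

Let $W^\pm$ be the space of $\rho^\pm$-equivariant forms on $X''$ which have at
most simple poles over $t=0$ and are holomorphic elsewhere.
\end{num}

\begin{lemma}\label{lemcore}
\begin{enumerate}
\item The residue over $t=0$ gives an isomorphism $W^+\to U_1$, and a
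surjection $W^-\to\ov U_1$ with a one-dimensional kernel $\bC\eta$.
\item The map $\alpha\mapsto(\alpha,\eta)$ is injective on $W^+$.
\item In the coordinate $v=\sqrt t$ we have $\eta=(\xi+O(v))\,dv$, where
\[
\xi=\xi'(e_1-ie_2)+\xi''(e_3-ie_4),\qquad|\xi'|\neq|\xi''|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
View equivariant forms as multivalued forms on the $t$-line. Such a form is
holomorphic on $X''$ exactly where it is locally square integrable. On the last
four coordinates the monodromy is a sum of trivial characters and of characters
of $\sqrt t$, and these contribute no forms to $W^\pm$. The first four
components are the pull-backs by the $y^{(j)}$ of a single form
\[
\frac{g(y)\,dy}{(y^2-1)^{1/4}}\quad\text{for }W^+,\qquad
\frac{g(y)\,dy}{(y^2-1)^{3/4}}\quad\text{for }W^-,
\]
where $g$ is rational, with at most simple poles at $0$ and $c$ and no other
finite pole. Integrability at $y=\infty$ gives
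$g\in\langle 1/y,1/(y-c)\rangle$ for $W^+$, and
$g\in\langle1,1/y,1/(y-c)\rangle$ for $W^-$. A residue is fixed by the local
monodromy $\pm\eps$, so it lies in the plane $U_1$, respectively $\ov U_1$. It
vanishes only when $g$ has no pole. This proves (1), with $\eta$ given by
$g=1$.

For $0\neq\alpha\in W^+$, the product $(\alpha,\eta)$ is the trace under $f$ of
\[
\frac{\ell(y)\,dy^2}{y(y-c)(y^2-1)},
\]
where $\ell\neq0$ has degree at most one. Some root of $y^3-2y+c$ is not a zero
of $\ell$, and the trace has a pole at the corresponding critical value. This
proves (2).

Equivariance gives $\eps\xi=\xi$, so $\xi\in U_1$. Evaluating
$|y^2-1|^{-3/4}|dy/dv|$ at $y=0$ and at $y=c$, we find $|\xi'|=c^{-1}$ and
$|\xi''|=c^{-1}(1-c^2)^{-1/4}$.
\end{proof}

\section{The Prym map in signature $(3,4)$}\label{sec:seven}

\begin{num}
We apply \ref{nodal} to the five roots
\begin{gather*}
r_1=[1,0,1,0],\qquad r_2=[1,0,0,1],\qquad r_3=[\kappa,\kappa,\kappa,\kappa],\\
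r_4=[\kappa,\ov\kappa,\kappa,\ov\kappa],\qquad r_5=[1,1,0,0].
\end{gather*}
For $j\leq4$ we have $(r_j,r_5)=1$, and the last two entries of $r_j$ form the
vector $y_j$. Hence
\[
R:=\Bigl\{a\in\bC^5:\sum a_ju_j\in U_1\Bigr\}=N\oplus\bC .
\]
The $u_j$ span $U$, and the only relation among them is $a^0=(1,0,-1,i,0)$.
With $\xi$ as in Lemma \ref{lemcore}, we compute in $\Lambda_\bC$ that
\begin{equation}\label{nonzero}
\Bigl(\sum a^0_jr_j,\ \xi\Bigr)=(1+i)\xi'+(i-1)\xi''\neq0 .
\end{equation}
\end{num}

\begin{lemma}\label{ten}
Let $w_5=1$, and let $w_1,\dots,w_5$ be distinct and sufficiently close to one
another. Then the following linear map on the $10$-dimensional space
$(R\otimes\ov R)\oplus\bC$ is injective:
\[
(T,\lambda)\longmapsto
\sum_{j,k}T_{jk}(\varphi_j^+,\varphi_k^-)+\lambda\,(\alpha_{a^0},\xi\,dw).
\]
\end{lemma}

\begin{proof}
Write the image as $F(w)\,dw^2$, and suppose that $F=0$. The double pole at
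$w_j$ has coefficient $2T_{jj}$, so the diagonal of $T$ vanishes. By Lemma
\ref{lemN}, the only entries left are $T_{j5}=a_j$ and $T_{5j}=b_j$ for
$j\leq4$, with $a\in N$ and $b\in\ov N$. For $j\leq4$ the residue of $F$ at
$w_j$ is
\[
\frac{a_j+b_j}{w_j-1}+\frac{(b_j-a_j)(r_j,\eps r_5)}{w_j+1}
+\lambda a^0_j(r_j,\xi).
\]
Multiply it by $w_j-1$. Together with the integral of $F/2\pi i$ over the
circle $|w-1|=\frac12$, this gives five linear forms on the five-dimensional
space of triples $(a,b,\lambda)$. As all $w_j$ tend to $1$, they converge to
\[
a_j+b_j\quad(j\leq4),\qquad
\ell(a,b)+\lambda\Bigl(\sum a_j^0r_j,\ \xi\Bigr),
\]
for some linear form $\ell$. These limits are independent, by $N\cap\ov N=0$
and \eqref{nonzero}. So the five forms are independent near the limit, and
$(a,b,\lambda)=0$.
\end{proof}

\begin{num}
Fix such $w_j$. Glue the point $w=\infty$ of $X'$ to the point $v=0$ of $X''$,
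both of which have stabilizer $\langle\eps\rangle$, and extend the gluing
$\Gamma$-equivariantly. This gives a nodal curve $X_0$. We smooth the base by
putting $t=\tau^2z$, so that the cover has the local equation
$w^{-1}v=\tau$, and we smooth the nodes of $X'$ as in \ref{nodal}. For small
$\tau\neq0$ we obtain a smooth $\Gamma$-cover $X_\tau$ of the $z$-line. Its
$15$ branch points are $0$, $\infty$, the ten points $w_j^2\pm\tau$, and three
points coming from the critical values of $f$.

Since the fibres are nodal and $\Gamma$ is finite, the spaces $V^\pm(X_\tau)$
form vector bundles over the whole $\tau$-disc. An element of $V^\pm(X_0)$ is a
form $\alpha_a$ or $\beta_b$ on $X'$, together with an element of $W^\pm$
having the opposite residue. Lemma \ref{lemcore}(1) gives
\[
V^+(X_0)\cong R,\qquad 0\to\bC\eta\to V^-(X_0)\to\ov R\to0 .
\]
In particular, $P(X_\tau)$ is a sevenfold of signature $(3,4)$.
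\end{num}

\begin{proposition}\label{inj}
For small $\tau\neq0$, the map $\mu$ of $X_\tau$ is injective.
\end{proposition}

\begin{proof}
Choose frames $\alpha^0,\alpha^1,\alpha^2$ and
$\beta^1,\beta^2,\beta^3,\tilde\eta$ of the two bundles, such that at $\tau=0$
the section $\alpha^0$ corresponds to $a^0$ and $\tilde\eta$ equals $\eta$.
Then $\alpha^0$ vanishes on $X''$ and $\tilde\eta$ vanishes on $X'$. So
$(\alpha^0,\tilde\eta)$ vanishes on $X_0$, and $(\alpha^0,\tilde\eta)/\tau$ is
a regular section of the square of the relative dualizing sheaf.

We compute $\tilde\eta/\tau$ on $X'$. Near the node $w^{-1}v=\tau$, the form
$\tilde\eta$ vanishes on $\{v=0\}$. It therefore equals $h(w^{-1},v)\,dv$, with
$h$ holomorphic and $h(0,0)=\xi$. Since $dv=\tau\,dw$, we get
\[
(\tilde\eta/\tau)|_{X'}=\xi\,dw+\beta_b\qquad\text{for some }b\in\bC^5 .
\]
On the disc $\{|z|\geq2\}\cup\{\infty\}$, the $\ov U_2$-component of
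$\tilde\eta$ is a single-valued holomorphic form for every small $\tau\neq0$,
by the description of the monodromy in \ref{core}. Its integral over the
boundary is zero. Dividing by $\tau$ and passing to the limit shows that
$\sum b_j\ov u_j\in\ov U_1$, that is, $b\in\ov R$. After subtracting from
$\tilde\eta$ a linear combination of the $\tau\beta^k$, we may assume that
$b=0$.

Now consider the twelve sections
\[
(\alpha^j,\beta^k),\qquad(\alpha^0,\tilde\eta)/\tau,\qquad
(\alpha^1,\tilde\eta),\qquad(\alpha^2,\tilde\eta).
\]
The first ten have independent restrictions to $X'$, by Lemma \ref{ten}. The
last two vanish on $X'$ and are independent on $X''$, by Lemma
\ref{lemcore}(2). So all twelve are independent on $X_0$, hence on $X_\tau$ for
small $\tau$. For $\tau\neq0$ they lie in the image of $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unif}]
By \ref{codiff} and Proposition \ref{inj}, the Prym map is a local isomorphism
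at $X_\tau$, so it is dominant. By Landherr's theorem \cite{L}, Hermitian forms
over $K$ are classified by their signature and their discriminant in
$\bQ^*/\mathrm{Nm}(K^*)$. In rank seven, multiplying a form by a positive
rational number $d$ multiplies the discriminant by the class of $d$. So any two
forms of signature $(3,4)$ are isometric up to a positive scalar. Every abelian
variety with Gaussian multiplication has a compatible polarization, and the
second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(A_s)_{s\in\cD}$ be the family of sevenfolds just obtained. By Theorem
\ref{unif} and Proposition \ref{constant}(1), there are a non-empty open set
$\Omega\subset\cD$ and a point $o\in\Omega$ with
$\Delta(A_s)\cong\Delta(A_o)$ for all $s\in\Omega$. By \ref{weil}, this says
that the Weil classes of $A_s\times\ov A_o$ are algebraic.

The components of the relative Hilbert scheme are proper and countable in
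number. Hence the set of $s\in\cD$ for which these classes are algebraic is a
countable union of closed analytic subsets. It contains $\Omega$, so it equals
$\cD$ by Baire's theorem. Thus $\Delta(A_s)$ is independent of $s\in\cD$.

An orthogonal basis for the Hermitian form gives a point $s$ with $A_s$
isogenous to $E^3\times\ov E^4$. It follows that
\begin{equation}\label{delta}
\Delta(A)\cong\Delta(E)^{\otimes p}\otimes\Delta(\ov E)^{\otimes q}
\end{equation}
for every $A$ of signature $(p,q)=(3,4)$. If $p\leq3$ and $q\leq4$, we apply
this to $A\times E^{3-p}\times\ov E^{4-q}$ and cancel invertible factors, which
gives \eqref{delta} for $A$. Therefore $\Delta(A\times E^{q-p})\cong\bC(-q)$,
and we conclude by \ref{weil}.
\end{proof}

\section{A divisor in the moduli space of split eightfolds}\label{sec:eight}

\begin{num}
We now apply \ref{nodal} to the eight roots
\[
r_j=[(1-i)y_j,0,0],\qquad r_{j'}=[y_j,y_j]\qquad(j=1,\dots,4),
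\]
and we attach no auxiliary cover. The smoothings $X_\tau$ of $X'$ have $18$
branch points. The monodromy is $\eps$ at $0$ and $\infty$, and a reflection at
each of the other sixteen. The residues at $\infty$ must now vanish, so
\[
V^+(X')=N\oplus N,\qquad V^-(X')=\ov N\oplus\ov N .
\]
Thus $P(X_\tau)$ has signature $(4,4)$. All components of $X'$ are rational, so
the vanishing cycles give an isotropic $K$-subspace of half the dimension.
Hence $P(X_\tau)$ is split.
\end{num}

\begin{proposition}\label{fifteen}
For a suitable choice of the eight points $w_j,w_{j'}$, the map $\mu$ of $X'$
has rank at least $15$.
\end{proposition}

\begin{proof}
Write $\mu(T)=F_T(w)\,dw^2$. Let $S$ be a set of indices, and choose
$l\in S$. The sum of the residues of $(w-w_l)F_T$ at the points indexed by $S$
is a linear form in $T$ which factors through $\mu$. Let the diameter of this
set of points become negligible compared with its distance to the other poles.
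The linear form then tends to
\[
Q_S(T)=\sum_{j,k\in S}T_{jk}\,(r_j,r_k).
\]
This limit can be taken simultaneously for sets which are pairwise nested or
disjoint. We use the eight singletons, the four pairs $S_j=\{j,j'\}$, and
\[
S_{34}=S_3\cup S_4,\qquad S_{134}=S_1\cup S_{34},\qquad
S_{1234}=S_2\cup S_{134}.
\]
It suffices to show that these fifteen forms $Q_S$ are independent. They are
real on the $16$-dimensional real space of Hermitian matrices $T$, and we
compute their common kernel there.

By Lemma \ref{lemN}, the singletons force the two diagonal blocks of $T$ to
vanish. Write $T_{jk'}=n_jMn_k^*$ and $h_{jk}=y_jy_k^*$, so that
$(r_j,r_{k'})=\re h_{jk}+\im h_{jk}$. Since $h_{jj}=1$, the pairs give
$\re(n_jMn_j^*)=0$. By Lemma \ref{lemN} again,
\[
M=iH,\qquad H=\begin{pmatrix}x_1&x_3+ix_4\\x_3-ix_4&x_2\end{pmatrix},
\qquad x_1,\dots,x_4\in\bR.
\]
For a union $S$ of pairs we now have
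$Q_S=-4\sum\im(n_jHn_k^*)\im h_{jk}$, the sum being over the unprimed indices
$j<k$ in $S$. Here $h_{12}=0$, and the other terms are as follows:
\[
\begin{array}{c|c|c}
jk&2\im h_{jk}&2\im(n_jHn_k^*)\\\hline
34&1&2x_4\\
13&-1&-x_1-x_3+x_4\\
14&-1&-x_2-x_3-x_4\\
23&-1&-x_1+x_3+x_4\\
24&1&x_2-x_3-x_4
\end{array}
\]
The last three sets thus give, successively, $x_4=0$, then $x_1+x_2+2x_3=0$,
and then $x_1+x_2-2x_3=0$. So the common kernel is a line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{divisor}]
The Hurwitz space through $X_\tau$ has dimension $15$. By Proposition
\ref{fifteen} and semicontinuity, the closure $Z$ of its image is a divisor in
a $16$-dimensional moduli space of split eightfolds. All inertia groups have
order two, so $\Delta(P(X))\cong\bC(-4)$ by Proposition \ref{constant}(2). The
Weil classes are therefore algebraic on a dense open subset of $Z$, and by
specialization on all of $Z$.

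Lift a very general point of $Z$ to $\cD$. Its orbit under the identity
component of its real Hodge group is a totally geodesic submanifold which
contains the germ of $Z$, so it has real codimension at most two. In an
irreducible symmetric space, the codimension of a proper totally geodesic
submanifold is at least the rank \cite{BO}, and here the rank is four. So the
orbit is $\cD$. The Hodge group is then that of a very general point of $\cD$,
namely $\SU(4,4)$ \cite{W}.
\end{proof}

\section{The Hodge conjecture at a very general point}\label{sec:hodge}

We finish with the proof of Corollary \ref{hodge}.

\begin{num}
In both cases \eqref{delta} holds for $A$. Moreover, the complexified Hodge
group of $A\times E$ contains $\mathrm{SL}(H^+)$, acting dually on $H^-$ and
trivially on $H^1(E)$. By the first fundamental theorem of invariant theory,
its invariants in tensor products of $H^+$ and $H^-$ are generated by the
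polarization and by the two determinants. So its invariants in
$H^*(A^m\times E^n,\bC)$ are spanned by the images of morphisms from lines
$\Delta(E)^{\otimes a}\otimes\Delta(\ov E)^{\otimes b}$. Such a line has Hodge
type $(a,b)$, and it is a Tate motive when $a=b$. Hence every Hodge class on
$A^m\times E^n$ is algebraic.
\end{num}

\begin{num}
Let $A$ be very general of signature $(3,4)$, with polarization $\theta$. Its
complexified Hodge group is $\mathrm{GL}(H^+)$. Each $H^k(A,\bC)$ is a
multiplicity-free sum of irreducible representations $\theta^jP_{a,b}$, where
$P_{a,b}$ is the primitive part of $\bigwedge^aH^+\otimes\bigwedge^bH^-$ and
$a+b\leq7$. Multiplication by $\theta^j$ raises the codimension of support by
$j$, and $P_{b,a}$ is conjugate to $P_{a,b}$. It is therefore enough to treat
$P_{a,b}$ with $a\leq b$.

If $b\leq4$, then $a\leq3$ and $P_{a,b}$ contains a non-zero holomorphic form,
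so there is nothing to prove. Let $d=b-4>0$. Choose a basis $v_1,\dots,v_7$ of
$H^+$, with $v_1,v_2,v_3$ of type $(1,0)$ and the others of type $(0,1)$. Let
$v_j^*$ be the dual basis of $H^-$. The primitive class
$v_1\wedge\dots\wedge v_a\wedge v_{8-b}^*\wedge\dots\wedge v_7^*$ has type
$(a+4,d)$. So it suffices to show that $P_{a,b}$ is supported in codimension
$d$.

By \eqref{delta} we have $\Delta(\ov A)\cong\Delta(E)(-3)$. This gives an
isomorphism of motives
\[
\textstyle\bigwedge^bH^-\cong\Delta(E)\otimes\bigwedge^{7-b}H^+(-d).
\]
Thus $P_{a,b}$ lies in the image of $H^l(A^2\times E)$ under an algebraic
correspondence, where $l=a+b-2d$. The inverse of the hard Lefschetz isomorphism
of an abelian variety is algebraic \cite{Li}. Together with the weak Lefschetz
theorem, this lets us replace $A^2\times E$ by a smooth $l$-dimensional linear
section. The correspondence is then a cycle of dimension $7-d$, and its
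projection to $A$ supports $P_{a,b}$. \qed
\end{num}

\end{document}
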